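# Poisson–Dirichlet loops and the local limit of critical-FK maps in high genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the critical Fortuin–Kasteleyn (cFK) random map, in which every loop has weight $\sqrt q$, when the genus is proportional to the number of edges. For $0<q\le 4$ we show that macroscopic loops cover an explicit positive fraction of the surface, and that their lengths follow the Poisson–Dirichlet law of parameter $\sqrt q$. We also prove that the map converges locally to an explicit planar map with infinitely many infinite clusters. Chen obtained the planar local limit by comparing the model, at subexponential cost, with a word of independent letters. We construct a killed Markov chain that plays the role of this word in high genus.

**Keywords.** Fortuin–Kasteleyn maps, loop $O(n)$ model, high genus, Poisson–Dirichlet distribution, local limits, peeling.

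**Mathematics Subject Classification.** 60K35, 60D05, 60F10, 05C80.

## 1 Introduction

**Maps and loops.** A *map of genus $g$* is a finite connected multigraph embedded in the closed oriented surface of genus $g$ so that all faces are disks. Maps are rooted at a corner and taken up to orientation-preserving homeomorphism. A *subgraph-rooted map* $(M,G)$ is a map $M$ with a spanning subgraph $G$. The dual edges that do not cross $G$ form the dual subgraph $G^\dagger$.

The interfaces between $G$ and $G^\dagger$ are disjoint closed curves, called *loops*, which together visit every corner once. The *length* of a loop is the number of corners it visits, and $\ell(M,G)$ is the number of loops.

**Local limit.** Two subgraph-rooted maps are at distance $d_{\rm loc}\le 2^{-R}$ if their balls of radius $R$ around the root vertex agree, subgraphs included. When the genus is proportional to the size, local limits were found for unicellular maps [1]. Budzinski and Louf then found them for triangulations [6], proving a conjecture of Benjamini and Curien [10], and for bipartite maps with prescribed degrees [7]. These results concern uniform maps. Bousquet-Mélou, Carrance and Louf [4] raise the problem of treating maps weighted by a model of statistical physics.

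**Loop lengths.** The Poisson–Dirichlet law $\mathrm{PD}(\nu)$ is the law of the decreasing rearrangement of $Y_1,(1-Y_1)Y_2,\dots$, where the $Y_i$ are independent with density $\nu(1-y)^{\nu-1}$ on $[0,1]$. It is conjectured to describe the macroscopic loops of oriented loop models with weight $\nu$ per loop, for instance on $\mathbb Z^3$ [14, 17]. Proofs are available in mean-field settings, such as random transpositions [18] and gluings of polygons with unconstrained genus [13]. We prove this prediction for a loop model on random surfaces with a non-trivial local geometry.

**cFK random map.** Let $\nu=\sqrt q$. On subgraph-rooted maps with $n$ edges and genus $g$, consider the probability measure
$$\mathbb Q_{n,g}(M,G)=\nu^{\ell(M,G)}/Z_{n,g}.$$
For $g=0$ this is the model of Sheffield [19] and Chen [9]. In every genus it is the fully packed loop $O(\nu)$ model, and it is self-dual. (In positive genus the random-cluster weight differs from it by a factor depending on the genus of $G$.)

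**Theorem 1.** *Let $q\in(0,4]$ and $g_n/n\to\theta\in(0,\frac12)$. Let $\tau>0$ be the constant in (4).*

1. *If $\ell_1\ge\ell_2\ge\cdots$ are the loop lengths under $\mathbb Q_{n,g_n}$, then $(\ell_i/2\tau n)_{i\ge1}$ converges to $\mathrm{PD}(\sqrt q)$ in finite-dimensional distributions.*
2. *$\mathbb Q_{n,g_n}$ converges for $d_{\rm loc}$ to a law $\mathbb Q_\infty$. Under $\mathbb Q_\infty$ the root lies on an infinite loop with probability $\tau$. Given this event, the map has the law $\mathbb Q^\circ$ of Section 2.3.*
3. *Under $\mathbb Q_\infty$, almost surely $M$ is planar and one-ended, and both $G$ and $G^\dagger$ have infinitely many infinite components.*

For $q=1$, the map $M$ is uniform and its convergence follows from [7]. The loops are then the interfaces of bond percolation with parameter $\frac12$. We make no claim for $q>4$, for $\theta=0$, or for fixed lattices.

Our strategy is the one used by Chen [9], following a suggestion in [19]. A planar cFK map is an i.i.d. word conditioned on an event of probability $e^{-o(n)}$. Hence every law of large numbers that holds for the word at an exponential rate holds for the map. In high genus we replace the word by a peeling exploration in the sense of Budd [5], which reveals whole loops as in [3]. We show that its law is dominated, up to a factor with arbitrarily small exponential rate, by an explicit killed Markov chain.

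Three further ideas have precedents. Random walks were used for large-genus asymptotics in [12]. The function $A$ below is an instanton action in the language of matrix models [15]. Identifying $\mathrm{PD}(\nu)$ through splitting and merging goes back to [16, 18, 14].

Section 2 defines the constants and the infinite map. Section 3 constructs the chain and proves the domination. Section 4 proves Theorem 1.

## 2 More on the cFK random map

### 2.1 Rings

Draw $G$ and $G^\dagger$, and draw through each corner an edge joining its vertex to its face. This cuts the surface into $2n$ triangles. Each triangle $z$ has one side in $G$ (colour 1) or in $G^\dagger$ (colour 2), called its *base*. The triangle across the base is the *companion* $\bar z$.

The triangles crossed by a loop form a *ring*. This is an annulus determined by a cyclic word of colours, with one boundary made of the bases of each colour. A boundary of length $0$ is a vertex. A subgraph-rooted map is thus a connected surface obtained from rings by gluing bases of equal colour in pairs, with a distinguished triangle. We give weight $\nu$ to each ring and weight $x$ to each gluing, that is, to each edge of $M$.

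### 2.2 Planar disks

Let $f_k=f_k(x)$ be the total weight of the planar ways to fill a circle of $k$ bases of one colour, with $f_0=1$. We call these fillings *disks*. Concatenation gives $f_{j+k}\ge f_jf_k$, and $f_1>0$. Hence $\rho=\rho(x):=\lim f_k^{1/k}$ exists and $f_k\le\rho^k$.

We use one external result:
$$\rho(x_c)=\tfrac12\qquad\text{for }x_c=\frac1{8(2+\nu)}.\tag{1}$$
Indeed, with weight $\sqrt{x_c}$ per triangle, the disk partition function $F_k=x_c^{-k/2}f_k(x_c)$ satisfies $F_k^{1/k}\to\sqrt{2(2+\nu)}$. This is [2, Corollary 1.2] for $q<4$ and [11, Theorem 1.4] for $q=4$.

A disk of perimeter $k$ has at least $k/2$ edges, so $\rho(x)<\frac12$ for $x<x_c$. The function $\log\rho$ is convex in $\log x$, so $\rho$ is locally Lipschitz. Since $\rho=\sup_k f_k^{1/k}$, we also have $\rho\uparrow\frac12$ as $x\uparrow x_c$.

For $x<x_c$ and $\rho<a<1-\rho$, set
$$W(a)=x\sum_{k\ge0}f_ka^{-k-1},\qquad u(a)=a-2W(a)-\nu W(1-a),\qquad v(a)=\int_\rho^au,$$
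and $A(x)=2v(\frac12)/x$. Let
$$\gamma_p=\nu\sum_{p'\ge0}\binom{p+p'-1}{p'}f_{p'}$$
be the weight of the rings with $p\ge1$ triangles of a given colour, one of them marked, whose other boundary is filled by a disk. Then $x\sum_p\gamma_pa^{p-1}=\nu W(1-a)$, so that
$$2x\sum_{j\ge0}f_ja^{-j-2}+x\sum_{p\ge1}\gamma_pa^{p-2}=1-\frac{u(a)}a .\tag{2}$$

**Lemma 2.** *The following hold.*

*(a) $u(\rho+)=0$ and $u>0$ on $(\rho,1-\rho)$. The function $v(a)+v(1-a)$ has its unique minimum at $\frac12$.*

*(b) $au(a)/v(a)$ is strictly decreasing.*

*(c) $A$ is differentiable on $(0,x_c)$, and $xA(x)^{2\theta}$ tends to $0$ at both ends of this interval.*

*Proof.* (a) Removing the first base of a disk gives Tutte's equation
$$f_k=x\sum_{j=0}^{k-2}f_jf_{k-2-j}+x\sum_{p\ge1}\gamma_pf_{k+p-2}\qquad(k\geq1).$$
Multiplying by $xa^{-k}$ and summing, we get
$$u(a)^2=\big(a-\nu W(1-a)\big)^2-4x+4x^2\sum_{p\geq 2}\gamma_p\sum_{i=0}^{p-2}f_ia^{p-2-i}.\tag{3}$$
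Since $\gamma_p\le\nu(1-\rho)^{-p}$, the right-hand side is analytic in $(x,a)$ for $|a|<1-\rho(x)$. If it vanished to even order at $a=\rho$, including order $0$, then $u$ and hence $W$ would extend analytically through $\rho$. This contradicts Pringsheim's theorem, so the order is odd and $u(\rho+)=0$.

As $\nu\le2$ and $|W'|$ is decreasing, we have $u'\ge1$ on $(\rho,\frac12]$. So $u>0$ there, and the zero of $u^2$ is simple. Finally,
$$u(a)-u(1-a)=2a-1+(2-\nu)\big(W(1-a)-W(a)\big)$$
is strictly increasing and vanishes at $\frac12$. This proves (a).

(b) By (2), $1-u(a)/a$ is strictly convex in $y=\log a$. Hence $au=a^2\cdot u/a$ is strictly log-concave in $y$, and so is its primitive $v=\int au\,dy$.

(c) By the implicit function theorem, $\rho$ is analytic and $u^2=(a-\rho(x))E(x,a)$, with $E$ analytic and positive for $a\in[\rho,\frac12]$. Substituting $a=\rho+s(\frac12-\rho)$ in the integral shows that $v(\frac12)$ is smooth in $x$. Since $u\le a$, we have $xA(x)\le\frac12-\rho(x)$, which gives both limits. ∎

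Let $x_\theta$ be a maximiser of $xA(x)^{2\theta}$. Any choice will do. With $x=x_\theta$, set
$$\tau=\frac{\theta\,u(1/2)}{2\,v(1/2)},\qquad \sigma=2u(\tfrac12).\tag{4}$$

### 2.3 The infinite map

Let $x=x_\theta$. A *strip* is a bi-infinite ring whose colours are independent and uniform. Start from a strip with a root triangle. To *peel* a free base, perform one of the following steps, where $w$ denotes the weight of the disk used.

- **(D)** Glue it to the base $j+1$ places to its left, or to its right, and fill the enclosed circle with a given disk. This has probability $xw\,2^{j+2}$.
- **(R)** Glue to it a given ring having $p$ triangles of its colour, and fill the other boundary of the ring with a given disk. This has probability $x\nu w\,2^{2-p}$.
- **(H)** Glue to it a new strip, conditioned to have the right colour at the glued triangle. This has probability $\sigma$.

These probabilities sum to $1$, by (2) at $a=\frac12$.

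First peel the base of the root triangle. Then treat the vertices in breadth-first order, peeling the base to the right of the current vertex until this vertex is no longer on the boundary. Each such step encloses the vertex with probability at least $4x$, so every vertex is completed and has finite degree. Let $\mathbb Q^\circ$ be the law of the resulting map. Its infinite loops are exactly the strips.

**Lemma 3.** *Part 3 of Theorem 1 holds under $\mathbb Q^\circ$.*

*Proof.* The part built after finitely many steps is simply connected, and these parts exhaust a non-compact surface without boundary. This surface is therefore a plane. It is tiled in a locally finite way by the finite faces of $M$, so $M$ is one-ended.

Infinitely many steps are made on each colour, hence infinitely many H steps. A strip attached by a base of colour 2 has everything built earlier on its dual side. Its primal side thus belongs to a new infinite component of $G$. The same holds for $G^\dagger$. ∎

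## 3 Comparison with a Markov chain

### 3.1 Exploration of a finite map

Put $b=\lceil\sqrt{\log n}\,\rceil$ and $\beta=\log^2n$. A loop is *major* if it is non-contractible and has length at least $b$. If there is no such loop, we insert a ring of two triangles in the root edge and call it major. This changes $n$, the weight and the count (5) below by bounded amounts, which we ignore.

List the $m\le2n/b+1$ major rings in uniformly random order, cut each one at a uniform triangle, and forget the root. Let $\mathcal L$ be the set of their triangles, ordered by concatenating the $m$ colour words. We write $\mathbb P$ for the law of this marked configuration, together with any randomness used below. Each marked configuration has probability at most $2n\,\nu^{\ell}/(m!\,Z_{n,g})$.

The exploration starts from the major rings, with no gluing revealed. The boundary circles of the revealed part are called *holes*. The unrevealed part is a union of maps with one boundary face per hole, which we view as a surface $\Sigma$ with boundary.

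At each step we choose a free base, by any rule depending on the past and on independent randomness, and we reveal its gluing. If the companion is new, we reveal its whole ring. If a component of $\Sigma$ has become a disk, we reveal it too. A hole of length $0$ counts as a disk.

No component of $\Sigma$ is a disk between steps, so a step creates at most one disk. There are six types of steps.

- **(D)** The base is glued within its hole, and one of the two new holes bounds a disk.
- **(R)** A new ring appears, and its other boundary bounds a disk.
- **(O)** A new ring appears, and the hole obtained by merging it with the current hole bounds a disk.
- **(C)** The base is glued to another hole, and the merged hole bounds a disk.
- **(H)** No disk appears, and the base is glued either to another hole, or within its hole leaving two holes of length at least $\beta$.
- **(E)** Any other step in which no disk appears.

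Let $\chi_i$ be the number of H steps of colour $i$, and $r$ the number of E steps. Each step raises the Euler characteristic of $\Sigma$ by one, and removing a disk lowers it by one. Therefore
$$\chi_1+\chi_2+r=2g-2.\tag{5}$$

*A ring revealed at an E step has fewer than $b$ triangles.* It is not major, so it suffices to show that it is non-contractible. Suppose it bounds a disk $\Delta$ in the closed surface. Every component of the revealed part either contains a non-contractible loop or is the only component. If the peeled base lies outside $\Delta$, then nothing in $\Delta$ has been revealed, and the step is of type R. If it lies inside, then the revealed part is connected and contained in $\Delta$, and the step is of type O.

### 3.2 The chain

Fix $x<x_c$ and a small $\eta>0$. Put $\delta=v(\rho+\eta)$ and $v_\eta=v-\delta$. By Lemma 2(a), $\delta=o(\eta)$ as $\eta\to0$. Error terms in $n$ are taken for fixed $x$ and $\eta$, and are uniform in the genus and in the exploration rule.

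A *state* $S$ consists of the exploration so far, together with the numbers $\chi_1,\chi_2,r$ of H and E steps still to come. We will sum over the initial values of these counters. Let $L_i$ be the total length of the holes of colour $i$.

Choose *caps* $\bar a_i\in[\rho+\eta,1-\rho-\eta]$, with $\bar a_i>\rho+\eta$ if $\chi_i>0$. Put $\Lambda=\sqrt n\log n$ and $\varphi(k)=(1-k/\beta)_+$. For $a_i\in[\rho+\eta,\bar a_i]$, define
$$\Psi_{\mathbf a}(S)=n^{3r/4}\prod_{\text{holes }h}\Lambda^{\varphi(|h|)}\ \prod_{i=1,2}\chi_i!\;a_i^{L_i}\Big(\frac{x}{v_\eta(a_i)}\Big)^{\chi_i},\qquad \Psi(S)=\min_{\mathbf a}\Psi_{\mathbf a}(S).$$
Let $\mathbf a(S)$ be a minimiser. If $\chi_i\ge1$, then $a_i>\rho+\eta$, and the first-order condition gives
$$\frac{L_i}{a_i}\le\chi_i\,\frac{u(a_i)}{v_\eta(a_i)}.\tag{6}$$
For a step from $S$ to $S'$ that reveals rings and gluings of total weight $w$, set
$$P(S,S')=w\,\Psi_{\mathbf a(S)}(S')/\Psi(S).$$

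**Lemma 4.** *There is $\kappa>0$, independent of $\eta$ and locally uniform in $x$, with the following property. If $\bar a_1+\bar a_2\le1$, or if $\bar a_1=\bar a_2\le\frac12+\kappa$, then $\sum_{S'}P(S,S')\le1+o(1)$, uniformly in $S$.*

*Proof.* Let the peeled hole have colour $i$ and length $k$, and write $a=a_i$ and $a'=a_{3-i}$. Changing the length of a hole by $j$ changes its factor $\Lambda^\varphi$ by at most $e^{|j|/\log n}$. The series below converge geometrically, so these corrections contribute $o(1)$. Up to such errors, the six types contribute as follows.

- Type D gives at most $2x\sum_{j\le k-3}f_ja^{-j-2}$.
- Type R gives at most $x\sum_p\gamma_pa^{p-2}$.
- Type O replaces the hole by one of the other colour and of length $p'$, with $\varphi(p')-\varphi(k)\le k/\beta$. Summing over rings gives
$$\nu x\sum_{j\ge k-1}f_j\,a^{-k}(1-a')^{k-2-j}=O\big((\rho/a)^k\big).$$
- Type H has at most $L_i$ targets. Each contributes at most $(1+o(1))\Lambda^{-\varphi(k)}v_\eta(a)/(\chi_ia^2)$. By (6), the total is at most $\Lambda^{-\varphi(k)}u(a)/a$.
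- Type C has $O(n)$ targets. A target on a hole of length $k'$ contributes at most $xf_{k+k'-2}\,a^{-k-k'}\Lambda^{-2}e^{(k+k')/\log n}=O(\Lambda^{-2})$. The total is $o(1)$.
- Type E has $O(2^b+\beta)$ possibilities, each contributing $O(\Lambda n^{-3/4})$. The total is $o(1)$.

Suppose first that $a+a'\le1$. Since $\nu\le2$, the O term is at most $2x\sum_{j\ge k-1}f_ja^{-j-2}$. These terms are missing from the D sum, so (2) bounds the total by $1+o(1)$.

Otherwise $a$ and $a'$ both lie within $\kappa$ of $\frac12$. If $k>\beta/2$, the O term is $o(1)$ and (2) applies again. If $k\le\beta/2$, the H term is $o(1)$, while the O term exceeds the missing terms by at most
$$C\sum_{p\ge1}\rho^p\big((\tfrac12-\kappa)^{-p}-(\tfrac12+\kappa)^{-p}\big)=O(\kappa).$$
For small $\kappa$ this is less than $u(a)/a$, and (2) concludes. ∎

After dividing by $1+o(1)$, the kernel $P$ defines a killed Markov chain. Write $P_{S_0}$ for its law started from $S_0$.

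A step has weight at most $P(S,S')\Psi(S)/\Psi(S')$. There are at most $n$ steps, and $\Psi=1$ at the end. The product of the weights of the steps is therefore at most $e^{o(n)}\Psi(S_0)$ times the probability of the history under $P_{S_0}$.

The initial holes contribute at most $\Lambda^{2m}$ to $\Psi(S_0)$, and a word can be cut into $m$ pieces in at most $\binom{2n}m$ ways. Since $m\le2n/b+1$,
$$\sum_m\frac{\nu^m\Lambda^{2m}}{m!}\binom{2n}{m}=\exp O\Big(\frac{n\log\log n}{b}\Big)=e^{o(n)} .$$
Now let $\mathcal A$ be a set of histories with given initial values $(L_1,L_2,\chi_1,\chi_2,r)$. Let $\mathcal N\le\binom{L_1+L_2}{L_1}$ be the number of concatenated colour words that occur in $\mathcal A$. We have shown that
$$x^nZ_{n,g}\,\mathbb P(\mathcal A)\le e^{o(n)}\,\mathcal N\,n^{3r/4}\prod_{i}\Big[\chi_i!\min_{\rho+\eta\le a\le\bar a_i}a^{L_i}\Big(\frac x{v_\eta(a)}\Big)^{\chi_i}\Big]\max_{S_0}P_{S_0}(\mathcal A).\tag{7}$$
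There are only polynomially many initial values, so summing over them costs $e^{o(n)}$.

### 3.3 The partition function

To use (7), we must show that it loses nothing at the exponential scale.

**Proposition 5.** *For every $x<x_c$, uniformly in $g\geq 1$,*
$$x^nZ_{n,g}\le e^{o(n)}(2g)!\,A(x)^{-2g}.$$
*For $x=x_\theta$ and $g=g_n$, the two sides agree up to a factor $e^{o(n)}$.*

*Proof.* **Upper bound.** Put $\chi=\chi_1+\chi_2$. Choose caps with $\bar a_1+\bar a_2=1$ and $v_\eta(\bar a_1):v_\eta(\bar a_2)=\chi_1:\chi_2$, and take $a=\bar a_i$ in (7). We have
$$\mathcal N\,\bar a_1^{L_1}\bar a_2^{L_2}\le1,\qquad \chi_1!\,\chi_2!\le(\chi+1)!\;\chi_1^{\chi_1}\chi_2^{\chi_2}\chi^{-\chi},\qquad \chi!\,r!\le(2g)!.$$
So the right-hand side of (7) is at most
$$e^{o(n)}(2g)!\;\frac{(Cn^{3/4})^r}{r!}\Big(\frac{x}{v(\bar a_1)+v(\bar a_2)-2\delta}\Big)^{2g}.\tag{8}$$
The middle factor is at most $e^{o(n)}$. Apply Lemma 2(a) and let $\eta\to0$.

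**Lower bound.** Let $x=x_\theta$, fix $a_-\in(\rho,\frac12)$, and let $N$ be large. Put
$$J=\lfloor Nv(\tfrac12)\rfloor,\qquad J_-=\lceil Nv(a_-)\rceil,\qquad J'=J-J_-.$$
Define $a_j$ by $Nv(a_j)=j$, and set $\bar k_j=Na_ju(a_j)$.

We fill a hole of length $k_J=\lfloor\bar k_J\rfloor$ in rounds $j=J,J-1,\dots,J_-+1$, choosing the peeled bases by a fixed rule. Round $j$ is a finite sequence of D and R steps on one hole, followed by one more gluing. It takes the total length of the holes from $k_j$ to $k_{j-1}$.

Let $w$ be the weight of such a sequence and $d$ its change of length. By (2), $\sum w\,a^d=a/u(a)$. Draw the sequences independently, that of round $j$ with probabilities $w\,a_j^{d}\,u(a_j)/a_j$. Then
$$\mathbb E[d_j-2]=-\frac{(au)'}{u}(a_j)=\bar k_{j-1}-\bar k_j+O(1/N).$$
The sum of the absolute changes of length within a sequence has an exponential tail, uniformly in $j$. With probability tending to one, this sum is at most $\log^2N$ in every round, and $|k_j-\bar k_j|\le N^{2/3}$ for all $j$ by Kolmogorov's inequality. We keep only these outcomes.

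For the last gluing of a round, allow every target after which all holes have length at least $\log^3N$. There are at least $\bar k_j-3N^{2/3}$ such targets, and the next sequence can then be carried out. At the end, fill the remaining holes with disks. These have total weight at least $f_1^{k_{J_-}}$.

Different choices give different fillings, because a gluing that cuts off at most $\log^2N$ bases is recognised as a D step. The total weight is thus at least the minimum, over the retained outcomes, of
$$e^{-o(N)}f_1^{k_{J_-}}\prod_j x\bar k_j\frac{a_j^{1-d_j}}{u(a_j)}=e^{-o(N)}f_1^{k_{J_-}}(xN)^{J'}\prod_ja_j^{k_j-k_{j-1}}.$$
We have $\log a_{j+1}-\log a_j=(1+o(1))/\bar k_j$. By summation by parts, the last product is at least $2^{-k_J}e^{-J'-o(N)}$. If $m'$ holes remain at the end, then $1\le m'=o(N)$ and the filling has genus $(J'+1-m')/2$.

Now take a rooted ring with $k_J$ triangles of each colour, in $4^{k_J}e^{-o(N)}$ ways, and fill both of its boundaries as above. Both $k_{J_-}/N$ and $J_-/N$ tend to $0$ as $a_-\downarrow\rho$. Moreover $(xN/e)^{2J'}\ge e^{-o(N)}(2J')!\,A^{-2J'}$. So for every $\varepsilon>0$ and all large $N$, there is $g'$ within $\varepsilon N$ of $Nv(\frac12)$ such that
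$$\sum_{n'}x^{n'}Z_{n',g'}\ge e^{-\varepsilon N}(2g')!\,A^{-2g'}.\tag{9}$$

It remains to reach exactly $(n,g)$. Fix a small $\zeta>0$. At $x_\theta$ we have $xA'/A=-1/(2\theta)$. The upper bound at $xe^{\pm h}$, with $h$ small, shows that the terms of (9) with $|n'-g'/\theta|\ge\zeta^2g'$ sum to at most $e^{-c(\zeta)g'}(2g')!\,A^{-2g'}$. Choosing $\varepsilon$ small and $N$ suitably, we find
$$g'=(1-\zeta+O(\zeta^2))g,\qquad n'=(1-\zeta+O(\zeta^2))n$$
such that $x^{n'}Z_{n',g'}\ge e^{-\zeta n}(2g')!\,A^{-2g'}$.

Put $g''=g-g'$. Since $\theta<\frac12$, we have $n-n'\ge2g''$. There are $(4g'')!/(4^{g''}(2g''+1)!)$ maps of genus $g''$ with one vertex and one face [20]. Add a path to such a map so that it has $n-n'$ edges, put all its edges in $G$, and attach it at the root corner. This operation is injective and preserves the number of loops. It gives
$$x^nZ_{n,g}\ge e^{-O(\zeta\log(1/\zeta))n}(2g)!\,A^{-2g}.$$
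Let $\zeta\to0$. ∎

### 3.4 Some properties of the exploration

From now on $x=x_\theta$ and $g=g_n$, and both caps equal $\frac12+\frac\kappa2$ unless stated otherwise. "With high probability" (w.h.p.) refers to $\mathbb P$.

Call the initial state *$\varepsilon$-typical* if the following hold.

- $|\chi_i-g|\le\varepsilon n$ and $|L_i-\tau n|\le\varepsilon n$ for $i=1,2$.
- In every interval $I$ of $\mathcal L$, every colour pattern of length $s\le1/\varepsilon$ occurs $2^{-s}|I|\pm\varepsilon n$ times.

**Proposition 6.** *There is a sequence $\varepsilon_n\to0$ such that the initial state is $\varepsilon_n$-typical w.h.p. Moreover, for every set $\mathcal A$ of histories with an $\varepsilon_n$-typical initial state,*
$$\mathbb P(\mathcal A)\le e^{C\delta n+o(n)}\max_{S_0}P_{S_0}(\mathcal A),\tag{10}$$
*where $C$ does not depend on $\eta$.*

*Proof.* We compare (7) and (8) with Proposition 5. If $r\ge\varepsilon n$, then (8) is smaller than $x^nZ_{n,g}$ by a superexponential factor. If $|\chi_1-\chi_2|\ge\varepsilon n$, the caps used in (8) stay away from $\frac12$. By Lemma 2(a), the bound (8) is then smaller by an exponential factor, once $\eta$ is small. Hence $\chi_i=g+o(n)$ w.h.p.

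For such counters, take $a=\frac12$ in (7). Since $\mathcal N\,2^{-L_1-L_2}\le1$, this gives (10) without any assumption on the $L_i$ or on the word.

Suppose that $|L_i-\tau n|\ge\varepsilon n$. By (4), the derivative at $\frac12$ of $L_i\log a-\chi_i\log v_\eta(a)$ is $2(L_i-\tau n)+O(\delta n)+o(n)$. Its second derivative near $\frac12$ is $O(n)$, and $\frac12$ lies strictly below the cap. The minimum in (7) therefore gains a factor $e^{-c\varepsilon^2n}$.

If the condition on patterns fails, then $\mathcal N\,2^{-L_1-L_2}\le e^{-c(\varepsilon)n}$ by the Azuma–Hoeffding inequality. In both cases the gain beats $e^{C\delta n}$ for small $\eta$. Finally, let $\varepsilon$ tend to $0$ slowly. ∎

The *size* of a step is the number of edges and triangles it reveals.

**Lemma 7.** *For every $\varepsilon>0$ there is $K$ such that, for any exploration rule, w.h.p. the steps of size greater than $K$ have total size at most $\varepsilon n$.*

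*Proof.* Let $\lambda=c\eta$, with $c$ a small constant. A disk with $e$ edges has at most $2e$ triangles. Weighting each step by $e^{2\lambda\cdot\text{size}}$ therefore at most replaces $x$ by $xe^{6\lambda}$ and adds a factor $e^{2\lambda}$ per triangle of the new ring. Since $\rho$ is locally Lipschitz, the series in the proof of Lemma 4 still converge, and the C and E terms remain $o(1)$. So $\sum_{S'}P(S,S')e^{2\lambda\cdot\text{size}}\le C_\eta$.

By (10) and Markov's inequality, the probability of failure is at most
$$o(1)+\exp\big(n\,(C\delta-c\eta\varepsilon+C_\eta e^{-\lambda K}+o(1))\big).$$
Choose $\eta$ with $C\delta<c\eta\varepsilon/2$, which is possible since $\delta=o(\eta)$. Then choose $K$ large. ∎

**Lemma 8.** *There is $C'$ such that, for every $\varepsilon>0$ and any exploration rule, w.h.p. at most $C'\varepsilon n$ edges are revealed after the first time $T$ at which $L_1+L_2\le\varepsilon n$.*

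*Proof.* Let $x'>x$. Define $\tilde v_\eta$ and $\tilde\Psi$ using $x'$ and the larger caps $\frac12+\kappa$. If $x'$ is close enough to $x$, then for all small $\eta$,
$$x'/\tilde v_\eta(\tfrac12+\kappa)\le x/v_\eta(\tfrac12+\tfrac\kappa2).$$
It follows that $\tilde\Psi\le\rho^{-\varepsilon n}\Psi$ at time $T$.

Repeat the proof of (10), using $\Psi$ before time $T$ and $\tilde\Psi$ after it. Each edge revealed after $T$ brings a factor $x/x'$. The probability of failure is thus at most
$$o(1)+e^{C\delta n+o(n)}\rho^{-\varepsilon n}(x/x')^{C'\varepsilon n}.$$
Take $C'$ large and $\eta$ small. ∎

## 4 Macroscopic loops and the local limit

### 4.1 The view from the major loops

Let $L=|\mathcal L|$, so that $L=2\tau n+o(n)$ w.h.p. Distances are now measured in the cubic adjacency graph of the triangles. A *marked ball* records the colours, the gluings and membership in $\mathcal L$. Under $\mathbb Q^\circ$, the marked triangles are those of the strips.

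Call $z\in\mathcal L$ *far* if $\bar z\in\mathcal L$ and the two triangles are either on different loops or at distance at least $b$ along their loop, in both directions.

Fix $R$, and divide $\mathcal L$ into $R$ equal intervals, called *bins*. Let $X(z)$ record the marked ball of radius $R$ around $z$, the bin of $z$, whether $z$ is far, and if so the bin of $\bar z$. Let $\mu$ be the corresponding law under $\mathbb Q^\circ$. Here the strips receive independent uniform bins, and "far" means that the first step is of type H. The law $\mu$ lives on a finite set.

**Proposition 9.** *The empirical law of $(X(z))_{z\in\mathcal L}$ converges in probability to $\mu$.*

*Proof.* Fix $\zeta>0$. In the construction of $\mathbb Q^\circ$, the *window* of a strip consists of the $2s+1$ triangles centred at the root, or at the triangle by which the strip was attached. Choose $K$, and then $s$, so large that with probability at least $1-\zeta$:

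- the ball is determined by at most $K$ steps;
- these steps and the ball involve no triangle of a strip outside the middle half of its window;
- each outer quarter of these windows has at least $s/8$ bases of each colour.

Call such a run *short*.

We explore the finite map in $T=\lfloor\varepsilon n\rfloor$ rounds, and arbitrarily afterwards. In round $k$, draw $z_k$ uniformly in $\mathcal L$ and apply the algorithm of Section 2.3 from $z_k$. Windows are now arcs of major rings. The round *succeeds* if it reproduces a short run, in windows whose bases were all free when the round began, and no two of which are within distance $b$ along a loop. We stop the round as soon as success becomes impossible. A successful round reveals $X(z_k)$.

Suppose that the initial state is typical and that the steps made so far have total size at most $\zeta'n$. Let $\zeta'$ and $\eta$ be small, given $\zeta$, $K$ and $s$. Then the following hold for the chain $P$.

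- All but a small proportion of the triangles of $\mathcal L$ have an entirely free window, and all but a small proportion of the free bases lie in $\mathcal L$. Since $ms=o(n)$, typicality shows that the bin and the window of $z_k$ have nearly their limiting law. The same holds for a uniform free base of a given colour.
- The ratio $L_i/\chi_i$ is close to the value of $au/v$ at $\frac12$. By Lemma 2(b), both coordinates of $\mathbf a(S)$ are close to $\frac12$.
- By the proof of Lemma 4, the D and R transitions are therefore dominated by those of Section 2.3, up to an error of small total mass. Each H target has probability at most $(\sigma+\text{small})/L_i$. Types C and E have probability $o(1)$.
- The current hole contains an outer quarter of a window, so type O has probability $O((\rho/a)^{s/8})$. We take $s$ large enough for this to be at most $\zeta/K$.

Let $B$ be any set of values of $X$. Comparing the at most $K$ steps of the round one by one, we find that the chain survives the round and either fails or returns a value in $B$ with conditional probability at most $\mu(B)+3\zeta$.

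Consider the histories in which the size bound holds throughout the $T$ rounds, and more than $(\mu(B)+4\zeta)T$ rounds are of this kind. By Chernoff's bound, they have weight at most $e^{-c\zeta^2T}$ under $P_{S_0}$.

The rounds contain at most $K\varepsilon n$ steps. By Lemma 7, the size bound therefore holds w.h.p. if $\varepsilon$ is small. Now choose $\eta$ so that $C\delta<c\zeta^2\varepsilon/2$. By (10), w.h.p. at most $(\mu(B)+4\zeta)T$ of the values $X(z_k)$ lie in $B$.

Given the marked configuration, the $z_k$ are independent and uniform. So w.h.p. the empirical law on $\mathcal L$ gives $B$ mass at most $\mu(B)+5\zeta$. This holds for all $B$ and all $\zeta$, which proves the claim. ∎

### 4.2 Proof of Theorem 1

**Most triangles are close to $\mathcal L$.** Fix $\varepsilon>0$. By Lemma 7, choose $K\le K'$ so that w.h.p. the steps of size greater than $K$ have total size at most $\varepsilon n$, and those of size greater than $K'$ have total size at most $\varepsilon n/K$.

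Give depth $0$ to the triangles of $\mathcal L$. When a ring is attached to a triangle of depth $d$, give its triangles the depths $d+1,d+2,\dots$ in cyclic order. The depth bounds the distance to $\mathcal L$. Always peel a free base of least depth, and let $T_j$ be the first time at which no free base has depth less than $jK'$.

At time $T_j$, the free bases that do not come from a step of size greater than $K'$ have depths in $[jK',(j+1)K')$. These sets of bases are disjoint for different $j$. Hence $L_1+L_2\le2\varepsilon n$ at time $T_j$ for some $j\le J:=\lceil2/\varepsilon\rceil$. By Lemma 8, only $O(\varepsilon n)$ triangles are revealed after $T_J$.

Among the steps before $T_J$, discard those of size greater than $K$. Discard also those that glue a base created by a step of size greater than $K'$. This removes at most $2\varepsilon n$ triangles. Every other step reveals only triangles within distance $K$ of a triangle of depth at most $(J+1)K'$. So w.h.p. all but $O(\varepsilon n)$ triangles are within distance $(J+2)K'$ of $\mathcal L$.

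**Local convergence.** Let $F$ be a function of the marked ball of radius $R$. For every $R'$,
$$\sum_{y:\,d(y,\mathcal L)\le R'}F(y)=\sum_{z\in\mathcal L}\ \sum_{y:\,d(y,z)\le R'}\frac{F(y)}{\#\{z'\in\mathcal L:d(y,z')\le R'\}}.$$
The inner sum depends only on the marked ball of radius $R+2R'$ around $z$, and the root is a uniform triangle. By Proposition 9, the law of the rooted map, restricted to the event that the root is within distance $R'$ of $\mathcal L$, converges to a measure $\mathbb Q^{R'}$.

This measure is carried by re-rootings of samples of $\mathbb Q^\circ$, and $\mathbb Q^0=\tau\,\mathbb Q^\circ$. The measures $\mathbb Q^{R'}$ increase with $R'$, and their mass tends to $1$ by the previous paragraph. Their limit $\mathbb Q_\infty$ is therefore the local limit for the adjacency graph of the triangles.

All vertices and faces of the limit have finite degree, so the convergence also holds for $d_{\rm loc}$. Together with Lemma 3, this proves parts 2 and 3.

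**Splitting and merging.** Proposition 9 holds with any number of bins. Hence, w.h.p. and uniformly over sets $I,I'\subset\mathcal L$ that are unions of a bounded number of intervals,
$$\#\{z\in I\text{ far}:\ \bar z\in I'\}=\sigma\,|I|\,|I'|/L+o(n).\tag{11}$$
A loop that is not major is revealed in a single step. By Lemma 7, the non-major loops of length at least $b$ thus contain $o(n)$ triangles in total. Put $p_i=\ell_i/(2\tau n)$ and pass to a subsequence along which $(p_i)$ converges in law. In the limit, $\sum_ip_i\le1$.

Write $\ell(z)$ for the length of the loop through $z$. If $\bar z$ is on the same loop, let $d(z)$ be the forward distance from $z$ to $\bar z$. Switching the corresponding edge of $M$ between $G$ and its complement splits this loop into two, of lengths $d(z)$ and $\ell(z)-d(z)$. This multiplies the weight by $\nu$, and switching the edge back merges the two loops.

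Therefore, for every function $F\ge0$ of two lengths and of the lengths of the remaining loops,
$$\mathbb E\sum_{\bar z\text{ on another loop}}F\big(\ell(z),\ell(\bar z),\text{rest}\big)=\nu\;\mathbb E\sum_{\bar z\text{ on the same loop}}F\big(d(z),\ell(z)-d(z),\text{rest}\big).\tag{12}$$

**No mass in intermediate loops.** Apply (12) to $F(k,k',\cdot)=\mathbf 1\{b\le k\le\varepsilon n,\ k'\ge b\}$.

Up to $o(n)$ exceptions, the triangles counted on the right are far. Either $z$ and $\bar z$ are within $\sqrt\varepsilon\,n$ of each other in the order of $\mathcal L$, or $z$ is within $\varepsilon n$ of the cut point of one of the $O(\varepsilon^{-1/2})$ loops longer than $\sqrt\varepsilon\,n$. By (11), the right-hand side is $O(\sqrt\varepsilon\,n)+o(n)$.

Let $I$ be the union of the major loops of length at most $\varepsilon n$. It is a union of $O(1/\varepsilon)$ intervals. By (11), it contains $\sigma|I|+o(n)$ far triangles, and only $O(\varepsilon n)$ of them have their companion on the same loop. The others are counted on the left of (12).

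Hence $\mathbb E|I|=O(\sqrt\varepsilon\,n)+o(n)$. Letting $\varepsilon\to0$, we get $\sum_ip_i=1$ almost surely in the limit.

**The Poisson–Dirichlet law.** For the limiting sequence, define measures $m_k$ on $(0,1]^k$ by
$$\int\Gamma\,dm_k=\mathbb E\sum_{i_1,\dots,i_k\text{ distinct}}p_{i_1}\cdots p_{i_k}\,\Gamma(p_{i_1},\dots,p_{i_k}).$$
Let $\Gamma$ be continuous with compact support in $(0,\infty)^{k+1}$. In (12), let $F$ be the sum of $p_{i_2}\cdots p_{i_k}\Gamma(\cdot,\cdot,p_{i_2},\dots,p_{i_k})$ over distinct remaining loops, with all lengths divided by $2\tau n$.

By (11), the number of triangles of a macroscopic loop $i$ whose companion is on a macroscopic loop $j\ne i$ is $\sigma Lp_ip_j+o(n)$. The number whose companion is on the same loop, with $d(z)/L\in[y,y']\subset(0,p_i)$, is $\sigma Lp_i(y'-y)+o(n)$. Divide (12) by $2\sigma\tau n$ and use bounded convergence:
$$\int\Gamma\,dm_{k+1}=\nu\int\!\!\int_0^{t}\Gamma(y,t-y,\mathbf r)\,dy\;m_k(dt,d\mathbf r).\tag{13}$$

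Take $k=1$ and integrate out the second variable. Since $\sum p_i=1$, we obtain
$$(1-y)\,m_1(dy)=\nu\,m_1((y,1])\,dy,\qquad m_1((0,1])=1.$$
The only solution is $m_1((y,1])=(1-y)^\nu$. By (13) and induction, $m_k$ has density $\nu^k(1-y_1-\cdots-y_k)^{\nu-1}$ on the simplex $\{\sum y_j<1\}$.

The first $k$ terms of a size-biased ordering of $(p_i)$ thus have density
$$\frac{\nu^k(1-y_1-\cdots-y_k)^{\nu-1}}{\prod_{j=1}^{k-1}(1-y_1-\cdots-y_j)}.$$
This is the density of the first $k$ terms of $Y_1,(1-Y_1)Y_2,\dots$. Every subsequential limit is therefore $\mathrm{PD}(\nu)$, which proves part 1. ∎
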